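\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}

\title[Intersection exponents of stable random walks]{Intersection exponents and the equilibrium measure of the range of stable random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

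\begin{document}

\begin{abstract}
We consider symmetric random walks on $\ZZ^d$, $d\le3$, attracted to the isotropic $\alpha$-stable law, when $\delta=2-d/\alpha$ is small and positive. We compute their intersection exponents to second order in $\delta$. This proves a long-range form of the $\eps$-expansion predicted by Cates and Witten and by Duplantier. It follows that the equilibrium measure of the range is multifractal, and that the capacity of the range at time $n$ is carried by $n^{1-K_d\delta^2/4+o(\delta^2)}$ sites, with an explicit constant $K_d>0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\{S_n\}_{n\ge0}$ be a random walk on $\ZZ^d$. Its law is denoted by $\bbP_x$ when $S_0=x$, and by $\bbP$ when $S_0=0$. We put $p_n(x)=\bbP(S_n=x)$ and $G(x)=\sum_{n\ge0}p_n(x)$. For $J\subseteq[0,\infty)$ let $\calR(J)$ be the set of sites visited at the integer times in $J$. We abbreviate $\calR[m,n]=\calR([m,n])$ and $\calR_n=\calR[0,n]$. If the walk is transient, the equilibrium measure and the capacity of a finite set $A$ are
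\[
e_A(x)=\bbP_x(S_n\notin A\text{ for all }n\ge1),\quad x\in A,\qquad \Capa(A)=\sum_{x\in A}e_A(x).
\]

Much is known about the total mass $\calC_n=\Capa(\calR_n)$. In this article we ask how this mass is spread over the range. Seen from one of its points, the range consists of two independent paths, so this is a question about non-intersection probabilities. Let $S^1,\dots,S^k,S'$ be independent copies of the walk, started at the origin unless stated otherwise. Denote their ranges by $\calR^1,\dots,\calR^k,\calR'$ and put $\calA(J)=\calR^1(J)\cup\dots\cup\calR^k(J)$. We write $\bbP'$ and $\bbE'$ for averages over $S'$ alone, and define the random variable
\[
Z_{k,n}=\bbP'\big(\calR'[1,n]\cap\calA[0,n]=\emptyset\big).
\]
For an integer $\lambda$, the moment $\bbE[Z_{k,n}^\lambda]$ is the probability that a packet of $\lambda$ walks avoids a packet of $k$ walks. The rates of polynomial decay of $\bbE[Z_{k,n}^\lambda]$, $\lambda\ge0$, are called the intersection exponents.

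We impose two assumptions.
\begin{itemize}
\item[(\textbf{A1})] The walk is symmetric, and it is irreducible and aperiodic as a Markov chain.
\medskip
\item[(\textbf{A2})] There is a regularly varying function $b$ of index $1/\alpha$ such that $S_n/b(n)$ converges in distribution to $X_1$. Here $\{X_t\}_{t\ge0}$ is the L\'evy process in $\R^d$ with $\bbE[e^{i\langle\theta,X_t\rangle}]=e^{-t|\theta|^\alpha}$.
\end{itemize}
For example, one can take $p_1(x)$ proportional to $(1+|x|)^{-d-\alpha}$, $0<\alpha<2$. Slowly varying corrections in $b$ are allowed, and no pointwise estimate on $p_1$ is required.

If $d/\alpha>2$, then two independent ranges meet finitely often and there is no decay. We are interested in the other side of this threshold, and we measure the distance to it by
\[
\delta=2-d/\alpha>0.
\]
For $d\in\{1,2,3\}$ this parameter can be arbitrarily small. With $\psi=\Gamma'/\Gamma$ we set
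\[
K_d=\frac d2\Big(\psi(1)-2\psi\big(\tfrac d4\big)+\psi\big(\tfrac d2\big)\Big),
\]
that is, $K_1=\frac\pi2+2\log2$, $K_2=4\log2$ and $K_3=3-\frac{3\pi}2+6\log2$. The main result is the following.

\begin{theorem}\label{main}
Let $d\in\{1,2,3\}$, $k\ge1$ and $\lambda_0>0$, and define
\begin{equation}\label{zeta}
\zeta(k,\lambda)=\frac{k\lambda}{2}\,\delta-\frac{K_d}{8}\,k\lambda(k+\lambda-3)\,\delta^2 .
\end{equation}
There are $\delta_0,C>0$, depending only on $d,k,\lambda_0$, with the following property. If the walk satisfies \textup{(\textbf{A1})} and \textup{(\textbf{A2})} with $0<\delta\le\delta_0$, then for all large $n$ and all $\lambda\in[0,\lambda_0]$,
\[
n^{-\zeta(k,\lambda)-C\delta^{2+1/25}}\le\bbE\big[Z_{k,n}^\lambda\big]\le n^{-\zeta(k,\lambda)+C\delta^{2+1/25}} .
\]
\end{theorem}

In particular, two walks avoid each other for $n$ steps with probability
\[
n^{-\delta/2-K_d\delta^2/8+O(\delta^{2+1/25})}.
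\]
The second-order term makes $\zeta(2,\cdot)$ strictly concave, so the equilibrium measure of the range is multifractal. To state a consequence, let $\calN_n$ be the least cardinality of a set $B\subseteq\calR_n$ such that $\sum_{x\in B}e_{\calR_n}(x)\ge\calC_n/2$.

\begin{theorem}\label{dimension}
Let $d\in\{1,2,3\}$. There are $\delta_0,C>0$ such that, under \textup{(\textbf{A1})} and \textup{(\textbf{A2})} with $0<\delta\le\delta_0$,
\[
\lim_{n\to\infty}\bbP\Big(\Big|\frac{\log\calN_n}{\log n}-\Big(1-\frac{K_d}{4}\delta^2\Big)\Big|\le C\delta^{2+1/50}\Big)=1 .
\]
\end{theorem}

Thus the capacity sits on a polynomially small fraction of the range. For $d/\alpha>2$, in contrast, $\calN_n\ge\calC_n/2$ grows linearly (see \cite[Section 2]{CSS}).

Let us say what is not proved. Theorem \ref{main} locates the upper and lower limits of $\log\bbE[Z_{k,n}^\lambda]/\log n$ up to the stated error, but we do not show that they coincide. We expect the true error to be $O(\delta^3)$. Finally, $\delta_0$ is small, so the simple random walk in $\ZZ^3$ is not covered.

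\subsection*{Outline of the proof}
On each scale an intersection has probability of order $\delta$ (Section \ref{S2}), and distant scales are almost independent. Hence $-\log Z_{k,n}$ is close to a sum of small local terms. We show that
\begin{itemize}
\item[(i)] to first order in $\delta$, each local term is an additive functional of $S^1,\dots,S^k$ (Proposition \ref{hitting});
\item[(ii)] the variance of this functional can be computed in closed form, which produces $K_d$ (Lemma \ref{variance}).
\end{itemize}
These facts give the variance of $\log Z_{k,n}$ to order $\delta^2$, but its mean only to order $\delta$. We therefore leave the mean as an unknown $\Lambda_k(n)$ and prove in Proposition \ref{moments} that
\[
\log\bbE\big[Z_{k,n}^\lambda\big]\approx-\lambda\Lambda_k(n)+\tfrac18K_d\,k\lambda^2\delta^2\log n .
\]
The unknown is then determined, to second order, by two exact facts. The first is the symmetry between the two packets. The second is that the exponent for $(k,\lambda)=(2,1)$ equals $\delta$, which follows from the growth rate of $\bbE[\calC_n]$.

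\subsection*{Literature overview and related results}
The study of $\calC_n$ goes back to Jain and Orey \cite{JO}. Limit theorems for finite-variance walks are due to Asselah, Schapira and Sousi \cite{ASS1,ASS2}, Chang \cite{Chang} and Schapira \cite{Schapira}. Cygan, Sandri\'c and \v Sebek \cite{CSS} proved a central limit theorem for stable walks with $d/\alpha>5/2$. They also described the behavior expected down to $d/\alpha=2$, by analogy with the results of Le Gall and Rosen \cite{LGR} on $\#\calR_n$. Their article is our starting point. Below $d/\alpha=2$ the local escape probabilities, of which $\calC_n$ is the sum, fluctuate on a polynomial scale, and the intersection exponents take over.

For the simple random walk in $d=2,3$, the existence of these exponents was shown by Burdzy and Lawler \cite{BL}. Lawler found the exponent for $(k,\lambda)=(2,1)$ and the logarithmic corrections in $d=4$ (see \cite{Lawler}), and he proved strict concavity in $\lambda$ for Brownian motion \cite{Lawler2}. The planar values were computed by Lawler, Schramm and Werner \cite{LSW} using conformal invariance. No such tool is available in $d=3$.

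In physics, the exponents are computed by a formal expansion in $d=4-\eps$. This was done to second order by Cates and Witten \cite{CW} and Duplantier \cite{Dup}, and to third order by von Ferber and Holovatch \cite{vFH}. If one formally puts $K_4=2$ and $\delta=\eps/2$ in \eqref{zeta}, then $-2\zeta(k,\lambda)$ becomes the first two terms of \cite[eq.\ (11)]{vFH}. Long-range models give a meaning to such expansions in integer dimension. They were introduced for this purpose by Fisher, Ma and Nickel \cite{FMN}, whose second-order formulas contain the same combination of digamma values. Slade \cite{Slade} proved first-order expansions for weakly coupled long-range $O(n)$ models, in the same sense of two-sided bounds as in Theorem \ref{main}. We know of no earlier rigorous expansion of intersection exponents, even to first order.

Several ingredients have predecessors. Lemma \ref{capacity} uses a renormalization inequality in the spirit of Aizenman \cite{Aiz} and Felder and Fr\"ohlich \cite{FF}. From Lawler's work \cite{Lawler} we take the argument of Lemma \ref{exact}, the use of concentration of Green function sums, and the idea of deducing other moments from one exactly known moment. Lemma \ref{product} combines the induction of the Lov\'asz local lemma \cite{EL} with a recursion for one-dependent events as in Haiman \cite{Haiman}.

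\section{On the growth of $\{\calC_n\}_{n\ge0}$}\label{S2}

From now on we assume (\textbf{A1}) and (\textbf{A2}), with $d\le3$ and $\delta>0$ small. The constants $c,C$, and those in $O(\cdot)$, depend only on $d,k,\lambda_0$. They depend neither on $\delta$ nor on the walk. On the other hand, the walk is fixed whenever we write $o(1)$, $\sim$, or ``for large $n$''. We use the parameters
\[
M=\big\lceil\exp\big(\log^2(1/\delta)\big)\big\rceil,\qquad L=\log M,\qquad\eta=\delta^{1/20},\qquad q=\delta L^2 .
\]
Note that $e^{-cL}$ is smaller than any power of $\delta$, and that $M^{C\delta}=1+O(\delta L)$.

Let $f_t$ be the density of $X_t$ and put $\mu=f_1(0)/(1-\delta)$. The index $\alpha$ stays in a compact subset of $[1/2,2)$. Hence $\|f_1\|_\infty$, $\|\nabla f_1\|_\infty$, $\|\nabla f_1\|_1$ and $\bbE|X_1|^{1/4}$ are at most $C$, and $f_1$ is bounded below on each compact set, uniformly in $\alpha$.

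We use three classical facts. The first is Skorokhod's invariance principle, by which $\{S_{\lfloor nt\rfloor}/b(n)\}_{t\ge0}$ converges to $\{X_t\}_{t\ge0}$. The second is the local limit theorem \cite{Rvaceva},
\begin{equation}\label{LLT}
\sup_{x\in\ZZ^d}\big|b(n)^dp_n(x)-f_1(x/b(n))\big|\to0 .
\end{equation}
The third is the convergence of moments of order less than $\alpha$ (see \cite[Section 5.2]{IL}). Together with L\'evy's maximal inequality it gives, for large $n$,
\begin{equation}\label{mom}
\bbE\max_{t\le n}|S_t|^{1/4}\le Cb(n)^{1/4}.
\end{equation}
By Scheff\'e's lemma, \eqref{LLT} also holds in $L^1$. Therefore, uniformly in $y$,
\begin{equation}\label{TV}
\sum_x|p_n(x-y)-p_n(x)|\le C\big(|y|/b(n)\big)^{1/4}+o(1).
\end{equation}

Define $\sigma(t)=\sum_{s\ge t}\|p_s\|_\infty$. By \eqref{LLT} and Karamata's theorem \cite{BGT}, this function is regularly varying of index $\delta-1$, and
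\begin{equation}\label{sigma}
\sigma(n)\sim\mu\,n\,b(n)^{-d},\qquad\sum_{t\le n}\sigma(t)\sim\frac{n\sigma(n)}{\delta}.
\end{equation}
Potter's bounds show that $\sigma(n)/\sigma(m)$ and $b(m)/b(n)$ are at most $2(m/n)^{1/2}$ when $m$ is large and $n\ge m$. The last exit decomposition gives, for finite $B$ and every $y$,
\begin{equation}\label{lastexit}
\bbP_y\big(\calR[t,\infty)\cap B\ne\emptyset\big)=\sum_{s\ge t}\sum_{x\in B}p_s(x-y)e_B(x)\le\sigma(t)\Capa(B).
\end{equation}

We start with a version of Khas'minskii's lemma.

\begin{lemma}\label{tails}
Let $\varphi\ge0$ be a monotone subadditive set function on $\ZZ^d$ which is continuous along increasing unions. Let $n\le\infty$ and $\sup_x\bbE_x[\varphi(\calR_n)]\le a$. Then $\bbP_x(\varphi(\calR_n)>3am)\le2^{-m}$ for all $x$ and all integers $m\ge1$.
\end{lemma}

\begin{proof}
Put $T_0=0$ and $T_{j+1}=\inf\{t\ge T_j:\varphi(\calR[T_j,t])>2a\}$. Since $\varphi(\{x\})\le a$, each piece $\calR[T_j,T_{j+1}]$ has $\varphi$-value at most $3a$. Hence $\varphi(\calR_n)>3am$ forces $T_m$ to be finite and at most $n$. By Markov's inequality and the strong Markov property, this has probability at most $2^{-m}$.
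\end{proof}

Write $\kappa(n)=\bbE[\calC_n]$. Lemma \ref{tails} shows that $\bbE[\calC_n^2]\le C\kappa(n)^2$.

\begin{lemma}\label{capacity}
For large $n$ we have $\kappa(n)\le C\delta/\sigma(n)$ and $\bbE[1/\calC_n]\le C\sigma(n)/\delta$. In particular, $\kappa(n)=n^{1-\delta+o(1)}$, and $\log\calC_n/\log n\to1-\delta$ in probability.
\end{lemma}

\begin{proof}
The variational formula for the capacity gives
\[
1/\calC_n\le(n+1)^{-2}\sum_{s,t\le n}G(S_s-S_t).
\]
Since $\bbE[G(S_t)]\le\sigma(t)$, the second bound follows from \eqref{sigma}.

For the first bound, let $A,B$ be finite and let $h_B(x)=\sum_yG(x-y)e_B(y)$ be the probability of hitting $B$ from $x$. By symmetry of $G$ we have $\Capa(B)=\sum_xe_{A\cup B}(x)h_B(x)$. As $h_B=1$ on $B$ and $e_{A\cup B}\le e_A$ on $A$,
\begin{align*}
\Capa(A\cup B)-\Capa(B)&=\sum_{x\in A}e_{A\cup B}(x)(1-h_B(x))\\
&\le\Capa(A)-\sum_{x\in A,\,y\in B}e_A(x)G(x-y)e_B(y).
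\end{align*}
Take $A=\calR_n-S_n$ and $B=\calR[n,2n]-S_n$, which are independent copies of $\calR_n$. By \eqref{mom} and the Cauchy--Schwarz inequality, there is a constant $R\le C$ such that
\[
\bbE\big[\calC_n;\ \max_{t\le n}|S_t|\le Rb(n)\big]\ge\kappa(n)/2 .
\]
By \eqref{LLT}, $G(x)\ge c\sigma(n)$ for $|x|\le2Rb(n)$. Therefore $\kappa(2n)\le2\kappa(n)-c\kappa(n)^2\sigma(n)$ for large $n$.

Put $a_n=\kappa(n)\sigma(n)$. Since $2\sigma(2n)/\sigma(n)\to2^\delta<1+\delta$, we obtain for large $n$
\[
a_{2n}\le(1+\delta)a_n(1-ca_n),\qquad\text{whence}\qquad\frac1{a_{2n}}\ge\frac1{1+\delta}\Big(\frac1{a_n}+c\Big).
\]
Iteration gives $\liminf_m1/a_{2^m}\ge c/\delta$, and the first bound follows by monotonicity of $\kappa$ and $\sigma$. The remaining assertions follow from the inequalities of Jensen and Markov.
\end{proof}

\begin{lemma}\label{annealed}
For large $m$, all $n\ge m$, and arbitrary starting points of $S$ and $S'$,
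\begin{align}
\bbP\big(\calR[0,m]\cap\calR'[n,\infty)\ne\emptyset\big)&\le C\delta\,(m/n)^{1/2},\label{far}\\
\bbP\big(\calR[0,\infty)\cap\calR'[m,n]\ne\emptyset\big)&\le C\delta\,\big(1+\log(n/m)\big).\label{near}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{lastexit}, the first probability is at most $\kappa(m)\sigma(n)$, and we apply Lemma \ref{capacity}. It is enough to prove \eqref{near} for $n=2m$. In that case either $\calR[0,m]$ meets $\calR'[m,\infty)$, or $\calR'[0,2m]$ meets $\calR[m,\infty)$. The probability is thus at most $(\kappa(m)+\kappa(2m))\sigma(m)\le C\delta$.
\end{proof}

It is convenient to place $Z_{k,n}$ between the two variables
\[
Z^-_{k,n}=\bbP'\big(\calR'[1,\infty)\cap\calA[0,n]=\emptyset\big),\qquad Z^+_{k,n}=\bbP'\big(\calR'[1,n]\cap\calA[1,n]=\emptyset\big).
\]
Exchanging the roles of the two packets shows that
\begin{equation}\label{symmetry}
\bbE\big[Z^+_{k,n}\big]=\bbE\big[(Z^+_{1,n})^k\big].
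\end{equation}
Splitting the walk at time $t\le n$ and reversing the first part gives
\begin{equation}\label{split}
\bbE\big[(Z^-_{2,n})^\lambda\big]\le\bbE\big[e_{\calR_n}(S_t)^\lambda\big]\le\bbE\big[(Z^-_{2,t\wedge(n-t)})^\lambda\big].
\end{equation}

\begin{lemma}\label{exact}
We have $\bbE[Z^-_{2,n}]=n^{-\delta+o(1)}$.
\end{lemma}

\begin{proof}
Put $F(n)=\bbE[Z^-_{2,n}]$. By transience, the probability that some site is visited more than $\log^2n$ times up to time $n$ decays faster than any power of $n$. Hence
\[
\sum_{t\le n}\bbE[e_{\calR_n}(S_t)]=\kappa(n)n^{o(1)}=n^{1-\delta+o(1)}.
\]
By \eqref{split}, $F(n)\le n^{-\delta+o(1)}$ and $\sum_{t\le n}F(t)\ge n^{1-\delta+o(1)}$. Fix $a>0$ and let $n=\lceil m^{1+a}\rceil$. The terms with $t\le m$ contribute at most $m^{1-\delta+o(1)}$ to the last sum, which is negligible. Since $F$ is non-increasing, $nF(m)\ge n^{1-\delta+o(1)}$. We conclude by letting $a\to0$.
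\end{proof}

\section{Variance estimates}

In this section we study the additive functional which will approximate hitting probabilities. For $s>0$ and an interval $I\subset(0,\infty)$ put
\[
\phi(s)=\int_0^\infty f_s(X_t)\,dt,\qquad\Phi(I)=\int_I\phi(s)\,ds .
\]
Since $f_t(0)=f_1(0)t^{\delta-2}$, we have $\bbE[\phi(s)]=\mu s^{\delta-1}$.

\begin{lemma}\label{variance}
If $I\subseteq(0,1]$, then $\Var\Phi(I)\le C/\delta$. Moreover, for $I'=[M,M^7)$ and $I''=[M^7,M^{13})$,
\begin{equation}\label{varformula}
\tfrac12\Var\Phi(I'')+\Cov\big(\Phi(I'),\Phi(I'')\big)=3K_d\,\mu^2L+O(\delta L^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $\eps=2\alpha-d=\alpha\delta$ and
\[
\gamma_\beta=\frac{\Gamma((d-\beta)/2)}{2^\beta\pi^{d/2}\Gamma(\beta/2)}.
\]
We use the following standard formulas (see \cite[Chapter I]{Landkof}). The Green function of $X$ is $\gamma_\alpha|x|^{\alpha-d}$. The kernels $\gamma_\beta|x|^{\beta-d}$ form a convolution semigroup as long as $0<\beta<d$. Finally,
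\begin{equation}\label{riesz}
(2\pi)^{-d}\int_{\R^d}\big(\cos\langle\theta,x\rangle-1\big)|\theta|^{-d-\eps}\,d\theta=\gamma_{d+\eps}|x|^\eps .
\end{equation}

Put $u_s(x)=\int_s^\infty f_t(x)\,dt$, so that $u_0$ is the Green function, $u_s(0)=\bbE[\phi(s)]$ and $\int u_0f_1=\mu$. By the Markov property, $\chi(s)=\Cov(\phi(1),\phi(s))$ equals $\chi_1(s)+\chi_2(s)$, where
\[
\chi_1(s)=\int u_0f_1\,\big(u_s-u_s(0)\big)\le0,\qquad\chi_2(s)=\int u_0f_s\,u_1\ge0 .
\]
Fourier inversion gives
\[
u_s(0)-u_s(x)=(2\pi)^{-d}\int\big(1-\cos\langle\theta,x\rangle\big)|\theta|^{-\alpha}e^{-s|\theta|^\alpha}d\theta\le C|x|^{\alpha/2}s^{\delta-3/2},
\]
so $|\chi_1(s)|\le Cs^{\delta-3/2}$. Since $u_1\le(\mu u_0)^{1/2}$, we also have
\[
\chi_2(s)\le C\,\bbE[u_0(X_s)^{3/2}]\le Cs^{-3(1-\delta)/2}.
\]
Hence $|\chi(s)|\le Cs^{-5/4}$ for $s\ge1$.

By scaling, the process $\{e^{(1-\delta)y}\phi(e^y)\}_{y\in\R}$ is stationary. Its covariance function $w(y)=e^{(1-\delta)y}\chi(e^y)$ is therefore even, and $|w(y)|\le Ce^{-|y|/4}$. We have
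\[
\Cov\big(\Phi(I_1),\Phi(I_2)\big)=\int_{\log I_1}\int_{\log I_2}e^{\delta(y+y')}w(y-y')\,dy'\,dy .
\]
This proves the first assertion. It also shows that the left side of \eqref{varformula} is
\[
\int_{7L}^{13L}\int_L^ye^{\delta(y+y')}w(y-y')\,dy'\,dy=3L\int_\R w+O(\delta L^2).
\]
As $\int_0^\infty\chi(s)\,ds=\int_\R e^{\delta y}w(y)\,dy=\int_\R w+O(\delta)$, it remains to prove that
\begin{equation}\label{intchi}
\int_0^\infty\chi(s)\,ds=K_d\,\mu^2+O(\delta).
\end{equation}

We integrate $\chi_1$ and $\chi_2$ separately, by Tonelli's theorem. By \eqref{riesz},
\[
\int_0^\infty\chi_1=\gamma_\alpha\gamma_{d+\eps}\,\bbE|X_1|^{\alpha+\eps-d}.
\]
Since $u_0^2=\gamma_\alpha^2|x|^{\eps-d}$, the semigroup property gives
\[
\int_0^\infty\chi_2=\int f_1\,(u_0^2*u_0)=\frac{\gamma_\alpha^2\gamma_{\alpha+\eps}}{\gamma_\eps}\,\bbE|X_1|^{\alpha+\eps-d}.
\]
Here $\gamma_\alpha\bbE|X_1|^{\alpha+\eps-d}=\mu+O(\delta)$. In the sum of the remaining factors the poles at $\eps=0$ cancel:
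\begin{align*}
\gamma_{d+\eps}+\frac{\gamma_\alpha\gamma_{\alpha+\eps}}{\gamma_\eps}
&=\frac{2^{1-d-\eps}}{\pi^{d/2}\eps}\left(\frac{\Gamma(1+\frac\eps2)\,\Gamma(\frac{d-\eps}4)\,\Gamma(\frac{d-3\eps}4)}{\Gamma(\frac{d-\eps}2)\,\Gamma(\frac{d+\eps}4)\,\Gamma(\frac{d+3\eps}4)}-\frac{\Gamma(1-\frac\eps2)}{\Gamma(\frac{d+\eps}2)}\right)\\
&=\frac{2^{1-d}}{\pi^{d/2}\Gamma(d/2)}\Big(\psi(1)-2\psi\big(\tfrac d4\big)+\psi\big(\tfrac d2\big)\Big)+O(\delta).
\end{align*}
Finally, $f_1(0)=2^{1-d}\Gamma(2-\delta)/(\alpha\pi^{d/2}\Gamma(d/2))$ and $\alpha=d/2+O(\delta)$. The last expression is thus $K_d\mu+O(\delta)$, which proves \eqref{intchi}.
\end{proof}

For $J\subseteq[0,\infty)$ put $G_J(x)=\sum_{s\in J\cap\ZZ}p_s(x)$. The discrete counterpart of $\Phi(I)$ is
\[
\Phi_n(I)=\frac{\mu}{n\sigma(n)}\sum_{t\ge0}G_{nI}(S_t).
\]

\begin{lemma}\label{discrete}
For intervals $I\subseteq[1,M^{13}]$, the variables $\Phi_n(I)$ converge jointly in distribution to $\Phi(I)$, and all their moments converge. For large $n$ and all $m\ge1$ we have $\bbE[\Phi_n(I)^m]\le m!\,(CL)^m$.
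\end{lemma}

\begin{proof}
By \eqref{LLT},
\begin{equation}\label{LLTG}
\sup_x\Big|\frac{\mu}{\sigma(n)}G_{nI}(x)-\int_If_s(x/b(n))\,ds\Big|\to0
\end{equation}
for every interval $I$ bounded away from $0$ and $\infty$. The invariance principle now gives the convergence of the sum over $t\le Tn$, for any fixed $T$. The rest of the sum has mean at most $\mu|I|T^{\delta-1}+o(1)$, which is small for large $T$.

For every $x$ we have $\bbE_x[\Phi_n(I)]\le\mu(n\sigma(n))^{-1}\sum_{s\in nI}\sigma(s)\le CL$. Ordering the times and using the Markov property gives the moment bound, and hence uniform integrability.
\end{proof}

\section{Hitting probability estimates}

For $J\subseteq[0,\infty)$ and $B\subseteq\ZZ^d$ let
\[
H_J(B)=\bbP'\big(\calR'(J)\cap B\ne\emptyset\big).
\]
We write $\calA=\calA[0,\infty)$, and $\Phi^i_n$ for the functional $\Phi_n$ of the walk $S^i$. The goal of this section is the following approximation. Its two terms have mean of order $\delta$ on each scale.

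\begin{proposition}\label{hitting}
Let $I\subseteq[1,M^{13}]$ be an interval. For large $n$,
\[
\bbE\Big|H_{nI}(\calA)-\frac{\delta}{2\mu}\sum_{i=1}^k\Phi_n^i(I)\Big|\le C\delta\eta L^2 .
\]
\end{proposition}

\begin{proof}
Put $H=H_{nI}(\calA)$, $g=\delta/(2n\sigma(n))$ and $J=[n/M,M^{14}n]$. Let $\nu(x)$ be the total number of visits of $S^1,\dots,S^k$ to $x$, and write $G_{J'}\nu(x)=\sum_yG_{J'}(y-x)\nu(y)$. We have to compare $H$ with $gG_{nI}\nu(0)$. By \eqref{near}, $\bbE[H]\le C\delta L$. The idea is that the potential of $g\nu$ is close to $1$ on most of $\calA$.

\medskip\noindent\emph{Step 1: the local potential.}
Let $h=M^{-2}$ and $0<r<h$. For an integer $t\ge hn$ define
\[
Q_{i,t}(x)=g\sum_{|t'-t|\le hn}G_{[rn,hn]}(S^i_{t'}-x).
\]
The law of $Q_{i,t}(S^i_t)$ does not depend on $t$. By \eqref{LLTG} and the invariance principle, this variable is bounded uniformly in $n$ and converges in distribution to $Q=\frac{\delta}{2\mu}(\Psi+\Psi')$. Here $\Psi$ and $\Psi'$ are independent copies of $\int_0^h\int_r^hf_s(X_t)\,ds\,dt$.

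The difference $\Phi([r,h])-\Psi$ is non-negative and has mean at most $\mu$. The variable $\frac\delta\mu\Phi([r,h])$ has mean $h^\delta-r^\delta=1-r^\delta+O(\delta L)$, and by Lemma \ref{variance} its variance is at most $C\delta$. Consequently,
\begin{equation}\label{conc}
\bbE|Q-1+r^\delta|\le C\delta^{1/2},\qquad\bbP(Q\le1-r^\delta-\eta)\le C\delta\eta^{-2}.
\end{equation}

\medskip\noindent\emph{Step 2: upper bound on $H$.}
Choose $r$ so that $r^\delta=\eta$. Cover $J$ by consecutive intervals of $\lceil r^8n\rceil$ integers, and call their images under $S^1,\dots,S^k$ pieces. A piece of $S^i$ which begins at time $t$ is \emph{thin} if $Q_{i,t}(x)<1-3\eta$ at one of its sites $x$.

For $s\le1$ we have $\|\nabla f_s\|_\infty\le Cs^{-(d+1)/\alpha}\le Cs^{-4}$. So \eqref{LLTG} gives
\[
|Q_{i,t}(x)-Q_{i,t}(y)|\le Cr^{-3}|x-y|/b(n)+o(1),
\]
uniformly in $x$ and $y$. By \eqref{mom}, the piece stays within distance $r^{7/2}b(n)$ of $S^i_t$, except with probability $Cr^{1/8}$. In that case $Q_{i,t}$ varies by less than $\eta$ on the piece. By \eqref{conc}, a piece is therefore thin with probability at most $C\delta\eta^{-2}$.

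Let $m=\lfloor t/2\rfloor\le t-hn$. The increments of $S^i$ after time $m$ determine whether the piece is thin. They also determine a set $B$ such that the piece equals $S^i_m+B$. By symmetry, $\{S'_s-S^i_m\}_{s\ge0}$ has the law of $\{S_{m+s}\}_{s\ge0}$. By \eqref{lastexit} and the Cauchy--Schwarz inequality, the probability that the piece is thin and is hit by $S'$ is at most
\[
\sigma(m)\,\bbE[\Capa(B);\text{ thin}]\le C\sigma(m)\,\kappa(\lceil r^8n\rceil)\,\delta^{1/2}\eta^{-1}.
\]
The sum of $\sigma(m)$ over all pieces is at most $CLr^{-8}\sigma(n)$. By Lemma \ref{capacity}, $\kappa(\lceil r^8n\rceil)\le C\delta r^{8(1-\delta)}/\sigma(n)$. Hence $S'$ hits a thin piece with probability at most
\[
C\delta L\,\delta^{1/2}\eta^{-9}=C\delta\eta L .
\]
By \eqref{far}, the set $\calR'(nI)$ meets $\calA([0,\infty)\setminus J)$ with probability at most $C\delta M^{-1/2}$.

Let $\tau$ be the first time in $nI$ at which $S'$ visits a piece that is not thin. We have shown that $\bbE[H-\bbP'(\tau<\infty)]\le C\delta\eta L$. Put $I^+=I+[0,h]$. The strong Markov property gives
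\[
gG_{nI^+}\nu(0)\ge\bbE'\big[gG_{[rn,hn]}\nu(S'_\tau);\ \tau<\infty\big]\ge(1-3\eta)\,\bbP'(\tau<\infty).
\]
Replacing $I^+$ by $I$ changes the mean of the left side by at most $kg(hn+1)\sigma(n)\le C\delta h$. Therefore
\[
\bbE\big(H-gG_{nI}\nu(0)\big)^+\le C\delta\eta L .
\]

\medskip\noindent\emph{Step 3: lower bound on $H$.}
Now choose $r$ so that $r^\delta=\delta$. Let $\nu_*$ count only the visits up to time $2M^{14}n$, and write $G\nu_*=G_{[0,\infty)}\nu_*$. For $t\in J$ we have $gG\nu_*(S^i_t)\ge Q_{i,t}(S^i_t)$. By \eqref{sigma},
\[
\bbE[gG\nu_*(S^i_t)]\le2g\sum_{s\le2M^{14}n}\sigma(s)+kg\sum_{s\le2M^{14}n}\sigma(t+s)\le1+C\delta L .
\]
Together with \eqref{conc}, these facts give $\bbE|gG\nu_*(S^i_t)-1|\le C\delta^{1/2}$. Hence
\begin{equation}\label{thick}
\bbP\big(gG\nu_*(S^i_t)>1+\eta\big)\le\eta^2,\qquad t\in J.
\end{equation}

Let $\nu'$ count only the visits $S^i_t$ with $t\in J$ and $gG\nu_*(S^i_t)\le1+\eta$. Then $gG\nu'\le1+\eta$ on the support of $\nu'$. Stopping $S'$ when it first meets this support during $nI$, we obtain
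\[
gG_{nI}\nu'(0)\le(1+\eta)H .
\]
It remains to bound the mean of $gG_{nI}(\nu-\nu')(0)$. The times $t\notin J$ contribute at most
\[
Cg\,\frac nM\,\sigma(n)+Cg\,M^{13}n\,\sigma(M^{14}n)\le C\delta/M .
\]
For $t\in J$ we use
\[
\bbE[G_{nI}(S_t)^2]\le\|p_t\|_\infty\sum_{s,s'\in nI}p_{s+s'}(0)\le CL\,n\sigma(n)\,\|p_t\|_\infty,
\]
together with $\sum_{t\in J}\|p_t\|_\infty^{1/2}\le CL(n\sigma(n))^{1/2}$, which follows from \eqref{LLT}. By \eqref{thick} and the Cauchy--Schwarz inequality, these times contribute at most $C\delta\eta L^{3/2}$. Thus $\bbE(gG_{nI}\nu(0)-H)^+\le C\delta\eta L^{3/2}$, which finishes the proof.
\end{proof}

\section{Expansion of the exponents}

In this section we combine the scales. We first prove a lemma on products of almost one-dependent variables. We then apply it twice, first to $S'$ and then to $S^1,\dots,S^k$.

\subsection*{Products over scales}
Given variables $V_j=1-U_j$ with values in $[0,1]$, and with $U_j=0$ for $j<0$, put
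\[
y_j=\bbE[V_{j-1}U_j],\qquad v_j=\bbE[U_{j-1}U_j],\qquad w_j=\bbE[V_{j-3}U_{j-2}U_{j-1}U_j],
\]
and
\begin{equation}\label{theta}
\theta_j=y_j+\tfrac12y_j^2+y_jy_{j-1}-v_jy_{j-2}+w_j .
\end{equation}

\begin{lemma}\label{product}
Let $W$ be either $S'$ or $(S^1,\dots,S^k)$, with a deterministic starting point. Let $0=s_{-1}=s_0<s_1<\dots<s_{N+1}\le\infty$ be integer times with $s_{j+1}\ge Ms_j$ and $s_1\ge n_0$. Here $n_0$ is large and does not depend on the starting point. Suppose that, for $0\le j\le N$, the variable $V_j$ is a function of $\{W_t:Ms_{j-1}\le t\le s_{j+1}\}$ and $\bbE[U_j]\le Cq$. Then
\[
\log\bbE[V_0\cdots V_N]=-\sum_{j=0}^N\theta_j+O\big((N+1)q^3\big).
\]
Moreover, $\theta_j=y_j+O(q^2)$ and $\theta_j\ge-Cq^3$.
\end{lemma}

\begin{proof}
Let $\calF_i=\sigma(W_t:t\le s_{i+1})$ and $\Delta_h=W_{s_{h+1}}-W_{s_h}$. Let $0\le i\le N-2$, and let $\Xi\in[0,1]$ be a function of $V_{i+2},\dots,V_N$. It depends only on the positions from time $Ms_{i+1}$ on. Put $m=(M-1)s_{i+1}$. By the Markov property and \eqref{TV},
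\[
|\bbE[\Xi\,|\,\calF_i]-\bbE[\Xi]|\le D_i+\bbE[D_i],\qquad D_i=C\sum_{h\le i}\big(|\Delta_h|/b(m)\big)^{1/4}+o(1),
\]
where the term $o(1)$ is deterministic and vanishes as $n_0\to\infty$. By \eqref{mom} and Potter's bounds, the $h$-th summand has mean at most $CM^{-(i+1-h)/8}$. Adding the deterministic terms to the last summand, we get
\begin{equation}\label{mix}
|\bbE[\Xi\,|\,\calF_i]-\bbE[\Xi]|\le\sum_{h=0}^i\rho_{h,i},\qquad\bbE[\rho_{h,i}]\le\delta^44^{h-i},
\end{equation}
where $\rho_{h,i}\ge0$ is a function of $\Delta_h$. In particular,
\begin{equation}\label{sparse}
\bbE[U_{j-2}U_j]\le Cq^2,\qquad\bbE[U_{j-4}U_{j-2}U_j]\le Cq^3 .
\end{equation}

Put $\Pi_j=V_0\cdots V_j$, $P_j=\bbE[\Pi_j]$ and $x_j=1-P_j/P_{j-1}$, with $\Pi_j=1$ for $j<0$. Suppose that $x_h\le1/2$ for all $h\le i$. Since $\Delta_h$ is independent of $\Pi_{h-1}$,
\[
\bbE[\Pi_i\rho_{h,i}]\le P_{h-1}\delta^44^{h-i}\le2\delta^42^{h-i}P_i .
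\]
Hence \eqref{mix} yields
\begin{equation}\label{tilted}
\big|\bbE[\Pi_i\Xi]-P_i\,\bbE[\Xi]\big|\le4\delta^4P_i .
\end{equation}
This bound is trivial for $i<0$. If $x_h\le1/2$ for all $h<j$, then
\[
x_jP_{j-1}=\bbE[\Pi_{j-1}U_j]\le\bbE[\Pi_{j-2}U_j]\le(Cq+4\delta^4)P_{j-2}\le2(Cq+4\delta^4)P_{j-1}.
\]
By induction, $x_j\le Cq\le1/2$ for all $j$, and \eqref{tilted} holds for all $i$.

Using $\Pi_i=\Pi_{i-1}-\Pi_{i-1}U_i$ four times, we obtain
\[
\Pi_{j-1}U_j=\sum_{l=1}^4(-1)^{l-1}\Pi_{j-1-l}\,U_{j-l+1}\cdots U_j+\Pi_{j-5}\,U_{j-4}\cdots U_j .
\]
The last term is at most $\Pi_{j-6}U_{j-4}U_{j-2}U_j$. We take expectations, apply \eqref{tilted} and \eqref{sparse}, and divide by $P_{j-1}$. Since $P_{j-1-l}/P_{j-1}=1+x_{j-1}+\dots+x_{j-l}+O(q^2)$, this gives
\[
x_j=y_j+y_jx_{j-1}-v_jx_{j-2}+w_j+O(q^3).
\]
By \eqref{sparse}, $w_j=O(q^2)$, so $x_j=y_j+O(q^2)$. Substituting this back, we find that $0\le-\log(1-x_j)=\theta_j+O(q^3)$. All the assertions follow.
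\end{proof}

\subsection*{Moments of the escape probability}

\begin{proposition}\label{moments}
There are numbers $\Lambda_k(n)$, not depending on $\lambda$, such that for large $n$, all $\lambda\in[0,\lambda_0]$ and either sign,
\[
\log\bbE\big[(Z^\pm_{k,n})^\lambda\big]=-\lambda\Lambda_k(n)+\tfrac18K_d\,k\lambda^2\delta^2\log n+O\big(\delta^{2+1/25}\log n\big).
\]
\end{proposition}

\begin{proof}
Since $Z^-_{k,n}\le Z^+_{k,n}$, we need an upper bound for $Z^+_{k,n}$ and a lower bound for $Z^-_{k,n}$. Fix a large integer $n_0$. Put $t_0=0$, $t_j=n_0M^j$ for $j\ge1$, and
\[
I_j=[t_j,t_{j+1}),\qquad B_j=\calA(I_j).
\]
Let $N$ be defined by $n\in I_N$. Throughout, $S'$ starts at the origin. The walks $S^1,\dots,S^k$ start at the origin in the upper bound, and at a common point $-z$ in the lower bound.

\medskip\noindent\emph{Step 1: good blocks.}
Call $B_i$ \emph{good} if
\[
H_{I_j}(B_i)\le q\ \text{ for }|j-i|\le1,\qquad H_{I_j}(B_i)\le\delta^42^{-|j-i|}\ \text{ for }|j-i|\ge2 .
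\]
By \eqref{far}, $\bbE[H_{I_j}(B_i)]\le CM^{-(|j-i|-1)/2}$ for $|j-i|\ge2$. By Markov's inequality, the second condition thus fails with probability at most $\delta^4$. For $j\ge1$, Lemma \ref{tails} with $\varphi=H_{I_j}$ and \eqref{near} give $\bbP(H_{I_j}(\calA)>q)\le Ce^{-cL}\le\delta^4$. Both bounds hold for any starting point.

The only conditions left are those with $j=0$ and $i\in\{0,1\}$. They involve finitely many steps of each walk, so they hold with probability tending to one as $|z|\to\infty$. As $\alpha<2$, the support of $p_1$ is unbounded. We can therefore fix $z$ with $p_1(z)>0$ such that
\begin{equation}\label{bad}
\bbP(B_i\text{ is not good})\le C\delta^4
\end{equation}
for all $i\ge0$ when the walks start at $-z$, and for all $i\ge2$ when they start at the origin. Let $\widetilde B_i=B_i$ if $B_i$ is good, and $\widetilde B_i=\emptyset$ otherwise or if $i<0$.

\medskip\noindent\emph{Step 2: averaging over $S'$.}
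Let $E_j$ be the event that $\calR'(I_j)$ meets $\widetilde B_{j-1}\cup\widetilde B_j\cup\widetilde B_{j+1}$. Let $\vartheta_j$ be the positive part of the expression \eqref{theta}, formed with the indicators $U_i$ of the events $E_i$ and with the expectation $\bbE'$. It is a function of $B_{j-4},\dots,B_{j+1}$. Since $\bbP'(E_j)\le3q$, Lemma \ref{product} with $s_j=t_j$ gives
\begin{equation}\label{vartheta}
0\le\vartheta_j\le Cq,\qquad\vartheta_j=\bbP'(E_j\setminus E_{j-1})+O(q^2).
\end{equation}
We claim that, for every realization of $S^1,\dots,S^k$, both numbers
\[
\bbP'\Big(\calR'[0,t_N)\cap\bigcup_{i<N}\widetilde B_i=\emptyset\Big)\qquad\text{and}\qquad\bbP'\Big(\calR'[0,\infty)\cap\bigcup_{i\le N}\widetilde B_i=\emptyset\Big)
\]
are of the form
\begin{equation}\label{quenched}
\exp\Big(-\sum_{j\le N}\vartheta_j+O(Nq^3+1)\Big).
\end{equation}
Indeed, apply Lemma \ref{product} to the events that $\calR'(I_j)$ meets the union in question. In the second case we treat $[t_{N+2},\infty)$ as a single last interval. By the definition of good blocks, all these events have $\bbP'$-probability at most $4q$. For $j\le N-2$ they differ from $E_j$ by an event of $\bbP'$-probability at most $\delta^4$. For these $j$ the term $\theta_j$ therefore changes by $O(\delta^4)$, and taking its positive part changes it by $O(q^3)$. The boundedly many other terms are $O(q)$. This proves the claim.

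A block containing the origin has $H_{I_0}=1$, so it is not good. Hence, when the walks start at the origin, $Z^+_{k,n}$ is at most the first of the two numbers. In the other direction, we force the first step of $S'$ to be $z$ and translate by $-z$. This shows that $Z^-_{k,n}$ is at least $p_1(z)$ times the second number, computed for the walks started at $-z$, provided that their blocks $B_0,\dots,B_N$ are good.

\medskip\noindent\emph{Step 3: averaging over $S^1,\dots,S^k$.}
Put $\Theta_m=\vartheta_{6m}+\dots+\vartheta_{6m+5}$, $\Theta_{-1}=0$ and $N'=\lfloor N/6\rfloor$. The sum in \eqref{quenched} equals $\sum_{m\le N'}\Theta_m+O(q)$. For the upper bound let $V_m=e^{-\lambda\Theta_m}$. For the lower bound multiply this by the indicator that $B_{6m},\dots,B_{6m+5}$ are good.

In both cases $V_m$ is a function of $B_{6m-4},\dots,B_{6m+6}$. So Lemma \ref{product} applies with $s_m=t_{6m+1}$, $m\ge1$. By \eqref{bad} and \eqref{vartheta},
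\[
U_m=\lambda\Theta_m-\tfrac12\lambda^2\Theta_m^2+O(q^3)
\]
outside an event of probability at most $C\delta^4$. Inserting this in \eqref{theta}, we obtain
\begin{equation}\label{cumulant}
\log\bbE[V_0\cdots V_{N'}]=\sum_{m\le N'}\Big(-\lambda\bbE[\Theta_m]+\lambda^2\Sigma_m+O(q^3)\Big),
\end{equation}
where $\Sigma_m=\tfrac12\Var(\Theta_m)+\Cov(\Theta_{m-1},\Theta_m)$.

By \eqref{TV}, moving the starting point from $-z$ to the origin changes $\bbE[\Theta_m]$ and $\Sigma_m$ by $o(1)$ as $m\to\infty$. This changes \eqref{cumulant} by $o(\log n)$. From now on the walks start at the origin, and we define
\[
\Lambda_k(n)=\sum_{m\le N'}\bbE[\Theta_m].
\]

\medskip\noindent\emph{Step 4: computation of $\Sigma_m$.}
Let $m$ be large and $\ell=t_{6m-7}$. The intervals $I_j$ with $6m-7\le j\le6m+5$ partition $\ell[1,M^{13})$. By \eqref{far} and \eqref{bad}, the event $E_j$ differs from $\{\calR'(I_j)\cap\calA\ne\emptyset\}$ by an event of total probability at most $C\delta^4$. Hence \eqref{vartheta} gives
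\[
\bbE\big|\vartheta_j-\big(H_{I_{j-1}\cup I_j}(\calA)-H_{I_{j-1}}(\calA)\big)\big|\le Cq^2 .
\]
With $I'$ and $I''$ as in Lemma \ref{variance}, put
\[
\widehat\Theta_{m-1}=\frac\delta{2\mu}\sum_{i=1}^k\Phi^i_\ell(I'),\qquad\widehat\Theta_m=\frac\delta{2\mu}\sum_{i=1}^k\Phi^i_\ell(I'').
\]
Since $\Phi_\ell^i$ is additive in the interval, Proposition \ref{hitting} shows that
\[
\bbE|\Theta_{m-1}-\widehat\Theta_{m-1}|+\bbE|\Theta_m-\widehat\Theta_m|\le C\delta\eta L^2 .
\]
The variables $\Theta$ are at most $Cq$. By the moment bound in Lemma \ref{discrete}, truncating the variables $\widehat\Theta$ at level $q$ changes them by $O(e^{-cL})$ in $L^2$. Therefore replacing $\Theta$ by $\widehat\Theta$ changes $\Sigma_m$ by $O(\delta^2\eta L^4)$. By independence of the $k$ walks, Lemma \ref{discrete} and \eqref{varformula}, for large $m$,
\[
\Sigma_m=\frac{k\delta^2}{4\mu^2}\cdot3K_d\,\mu^2L+O(\delta^2\eta L^4)=\tfrac34K_d\,k\delta^2L+O(\delta^2\eta L^4).
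\]
Finally, $N'\sim\log n/(6L)$ and $\eta L^3\le\delta^{1/25}$. The result now follows from Step 2 and \eqref{cumulant}.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
We may assume that $\lambda_0\ge\max\{k,2\}$. Put $\beta=K_d\delta^2/8$ and $a_k=\Lambda_k(n)/\log n$. We write $\approx$ for equality up to $O(\delta^{2+1/25})$, for large $n$. Proposition \ref{moments} reads
\[
-\frac{\log\bbE[(Z^\pm_{k,n})^\lambda]}{\log n}\approx\lambda a_k-k\lambda^2\beta ,
\]
and we also use it with $1$ and $2$ in place of $k$. The symmetry \eqref{symmetry} gives $a_k-k\beta\approx ka_1-k^2\beta$. Therefore
\[
-\frac{\log\bbE[(Z^\pm_{k,n})^\lambda]}{\log n}\approx k\lambda\big(a_1-(k+\lambda-1)\beta\big).
\]
For $(k,\lambda)=(2,1)$, the left side with the minus sign tends to $\delta$ by Lemma \ref{exact}. Hence $a_1\approx\delta/2+2\beta$, and the right side becomes
\[
k\lambda\big(\delta/2-(k+\lambda-3)\beta\big)=\zeta(k,\lambda).
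\]
This proves the asserted bounds for $Z^-_{k,n}$ and $Z^+_{k,n}$, and thus for $Z_{k,n}$.\qed

\subsection*{Proof of Theorem \ref{dimension}}
Write $e=e_{\calR_n}$, $\delta'=\delta-K_d\delta^2/4$ and $u=\delta^{1/50}$. By \eqref{zeta},
\[
\zeta(2,1\pm u)=\delta\pm u\delta'-K_d\,\delta^2u^2/4 .
\]
By \eqref{split} and the bounds just proved for $Z^-_{2,n}$, there is a constant $C_1$ such that for large $n$
\[
\bbE\sum_{x\in\calR_n}e(x)^{1\pm u}\le n^{1-\delta\mp u\delta'+C_1\delta^2u^2}.
\]
Let $\varrho=(C_1+1)\delta^2u$, and let $T_n$ be the set of $x\in\calR_n$ with $n^{-\delta'-\varrho}\le e(x)\le n^{-\delta'+\varrho}$. For $x\in\calR_n\setminus T_n$,
\[
e(x)\le n^{u(\delta'-\varrho)}e(x)^{1+u}+n^{-u(\delta'+\varrho)}e(x)^{1-u}.
\]
Therefore
\[
\bbE\sum_{x\in\calR_n\setminus T_n}e(x)\le2n^{1-\delta-\delta^2u^2}.
\]
By Lemma \ref{capacity} and Markov's inequality, with probability tending to one the set $\calR_n\setminus T_n$ carries at most a quarter of the mass $\calC_n$. On this event
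\[
\tfrac14\,\calC_n\,n^{\delta'-\varrho}\le\calN_n\le\#T_n\le\calC_n\,n^{\delta'+\varrho}.
\]
Since $\log\calC_n/\log n\to1-\delta$ in probability and $1-\delta+\delta'=1-K_d\delta^2/4$, the proof is complete.\qed

\end{document}
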